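\documentclass[10pt,fleqn,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Existence and universality of the renormalisation fixed point for coupled map lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the period-doubling renormalisation transformation for spatially extended systems has a fixed point, and that this fixed point governs period doubling in diffusively coupled map lattices of every dimension. This was conjectured by Kuznetsov and Pikovsky in 1986.

When Feigenbaum maps are coupled on a lattice, each doubling of the period is expected to rescale amplitudes by $\alpha\approx-2.503$ and lengths by $\sqrt2$. Kuznetsov explained this in terms of a universal evolution operator, and predicted that a general coupling acts on large scales through just two components, one dissipative and one inertial.

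We show that the rescaled iterates converge to the universal operator for every finite-range, reflection-symmetric coupling whose inertial component vanishes and whose uniform attractor is linearly stable. The coupling need not be weak, linear or monotone. We also construct the nonlinear scaling limits that leave the fixed point in the parameter and inertial directions, with expansion factors $\delta$ and $\alpha/2$, and show that every other feature of the coupling, apart from its diffusion matrix, disappears in the limit. The fixed point is explicit: it is obtained from a heat equation with a quadratic impulse at each dyadic rational time. The proof establishes the stability of an approximate orbit in a weighted maximum norm.
\end{abstract}

\textit{2020 Mathematics Subject Classification (MSC).}
Primary 37E20; Secondary 37L60

\section{Introduction}

\paragraph{Period doubling and universality.}
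The period-doubling cascade of the family $y\mapsto1-ay^2$ is self-similar, with scaling factors $\delta\approx4.669$ in the parameter and $\alpha\approx-2.503$ in the state variable. Feigenbaum~\cite{Fei} and Coullet and Tresser~\cite{CT} traced these constants to a hyperbolic fixed point $g$ of the operator that squares a map and rescales it. Their explanation is now a theorem, through the work of Lanford~\cite{Lan}, Eckmann and Wittwer~\cite{EW} and, in much greater generality, Lyubich~\cite{Lyu}. Collet, Eckmann and Koch~\cite{CEK} extended it to maps in higher dimensions for which all the additional directions are contracted.

\paragraph{Critical scaling in spatially extended systems.}
An extended system has no such gap: perturbations of long wavelength relax arbitrarily slowly, and ever fewer of them can be ignored as one follows a fixed lattice towards larger scales. The standard example, studied by Kaneko~\cite{Kan} and many others, is the lattice
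\begin{equation}\label{eq:model}
u\mapsto f(u)+\varepsilon\,\triangle f(u)+b\,\triangle u,
\qquad
(\triangle u)(x):=\frac1{2d}\sum_{|\beta|=1}u(x+\beta)-u(x),
\end{equation}
where $x\in\mathbb Z^d$ and $f$ is a unimodal map applied at each site. The term in $\varepsilon$ is called \emph{dissipative} coupling, and the term in $b$ \emph{inertial} coupling.

Kuznetsov~\cite{Kuz85} found that, for two weakly coupled maps, these two couplings are multiplied by $2$ and by $\alpha$ at each doubling; see also Kook, Ling and Schmidt~\cite{KLS} and Kim~\cite{Kim}. Kuznetsov and Pikovsky~\cite{KP} proposed that period doubling in a dissipative medium is described by a universal nonlinear operator, which solves the doubling equation with an extra rescaling of space by $\sqrt2$. Kuznetsov~\cite{Kuz92,Kuz93} developed this into a scaling theory for general coupled map lattices, and Lema\^itre and Chat\'e~\cite{LC} argued that the same continuum limit holds for strong coupling. These works rest on formal perturbation theory and numerical evidence. We know of no earlier proof that the operator exists, or that any lattice converges to it.

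\paragraph{Rigorous methods for coupled maps.}
Much of the rigorous theory of coupled map lattices, beginning with Bunimovich and Sinai~\cite{BS}, concerns weakly coupled expanding maps. Bricmont and Kupiainen~\cite{BK} used renormalisation to derive a diffusion equation for coupled maps with a conservation law. In the present problem the nonlinearity survives in the limit, and two other ideas are useful. The first, due to Martens~\cite{Mar}, is to regard a deep renormalisation as a time-ordered composition of many maps whose nonlinearities are summable. The second is the Fourier method of Thom\'ee~\cite{Tho} for the stability of difference schemes in the maximum norm.

\paragraph{Contribution.}
We construct the universal operator and prove that it attracts every lattice in a large class: the local rule may be any reflection-symmetric $C^2$ function of finitely many sites whose uniform attractor is a linearly stable Feigenbaum attractor and whose inertial coefficient vanishes. We also prove the scaling limit with a rescaled parameter and a small rescaled inertial coefficient, which confirms Kuznetsov's classification of couplings at the nonlinear level (Theorem~\ref{thm:main}). For the lattice~(\ref{eq:model}) with $b=0$ and any $0<\varepsilon<1$, the convergence is uniform over all initial fields in the central interval, however rough (Corollary~\ref{cor:kaneko}).

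The main difficulty is that a general coupling satisfies no maximum principle, and that near the critical point an inertial term is divided by a very small derivative. The linearised dynamics is therefore not uniformly bounded. We show that it is large only at times when the nonlinearity is correspondingly small.

\subsection{Overview}

Section~\ref{sec:rg} defines the renormalisation transformation and the class of lattices. In Section~\ref{sec:method} we rewrite $2^n$ steps of the lattice as a Volterra equation along the critical orbit. Its nonlinear terms are bounded in Section~\ref{sec:orbit} and its linear terms in Section~\ref{sec:linear}. The universal operator is constructed in Section~\ref{sec:universal}, and the main results are stated and proved in Section~\ref{sec:results}. Section~\ref{sec:conclusions} lists some remaining problems.

\section{Renormalisation group transformation}\label{sec:rg}

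\subsection{The scalar operator}

By a \emph{unimodal map} we mean an even $C^2$ map $F:[-1,1]\to[-1,1]$ with $F(0)=1$, $F''(0)<0$ and $F'<0$ on $(0,1]$. Put $\lambda_F:=-F(1)$. We call $F$ \emph{renormalisable} if $0<\lambda_F<F(\lambda_F)$ and $F(F(\lambda_F))<\lambda_F$, and then set
\begin{equation*}
RF(y):=F(1)^{-1}F\bigl(F(F(1)y)\bigr).
\end{equation*}
We use the following known facts~\cite{Lan,EW,Lyu}. The operator $R$ has an analytic fixed point $g$, with $\lambda:=\lambda_g=-1/\alpha=0.3995\ldots$ and $|g'|>1$ on $[g(\lambda),1]$; see also the enclosures in~\cite{BOT}. In a space of even analytic maps, $g$ is hyperbolic, with a one-dimensional unstable manifold $(g_t)$ that can be parametrised so that $g_0=g$ and $Rg_t=g_{\delta t}$. The quadratic family crosses the stable manifold transversally. Of the value of $\lambda$ we need only
\begin{equation}\label{eq:lambda}
2\lambda^{4/5}<1<2\lambda^{2/3},\qquad\mbox{which implies}\qquad 2\lambda<1<4\lambda .
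\end{equation}
Fix a compact interval $J$, with $0$ in its interior, such that $g_{t/\delta^k}$ is renormalisable for all $t\in J$ and $k\ge1$.

\begin{defn}[Feigenbaum sequence]\label{def:feig}
Unimodal maps $f_n$ form a Feigenbaum sequence with parameter $t\in J$ if $f_n$ is $n$ times renormalisable for large $n$ and, in the $C^2$ norm,
\begin{enumerate}
\item[(i)] $f_n$ converges to an infinitely renormalisable map $f_\infty$;
\item[(ii)] $R^{n-k}f_n\to g_{t/\delta^k}$ for each $k\ge0$;
\item[(iii)] $\|R^mf_n-g\|\le C(\theta^m+\theta^{n-m})$ for $0\le m\le n$, with some $C$ and $\theta<1$.
\end{enumerate}
\end{defn}

The hyperbolicity of $g$ supplies such sequences~\cite{CEL,Lyu}. If an analytic family of even maps crosses the stable manifold transversally at the parameter $a_\infty$, then the maps with parameters $a_\infty+ct\delta^{-n}$ form a Feigenbaum sequence. Here $c\ne0$ depends only on the family, and the constants in (iii) are uniform in $t\in J$.

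For a given $n$ we write $F_m:=R^mf_n$ and $\Lambda_m:=f_n^{2^m}(0)$, so that $F_m(y)=\Lambda_m^{-1}f_n^{2^m}(\Lambda_my)$. We denote by $\mu$ the unique invariant probability measure on the Cantor attractor of $f_\infty$. It gives mass $2^{-m}$ to each of the $2^m$ periodic intervals of level $m$.

\subsection{The operator for extended systems}

A \emph{field} is a bounded Borel function $u:\mathbb R^d\to\mathbb R$, and $\|u\|$ is its supremum norm.

\begin{defn}[Renormalisation group transformation]
Let $\mathcal A$ be a nonlinear operator on fields that commutes with translations and acts on constants as a renormalisable map $F$. We define
\begin{equation*}
\cR\mathcal A:=S^{-1}\circ\mathcal A\circ\mathcal A\circ S,
\qquad (Su)(x):=F(1)\,u(x/\sqrt2),
\end{equation*}
on those fields for which the composition makes sense.
\end{defn}

Let $B=-B$ be a finite subset of $\mathbb Z^d$. A \emph{rule} is a $C^2$ function $\Psi:\mathbb R^B\to\mathbb R$ that is invariant under the reflection $\beta\mapsto-\beta$ of its arguments. It defines the lattice map
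\begin{equation*}
\Phi(u)(x):=\Psi\bigl((u(x+\beta))_{\beta\in B}\bigr).
\end{equation*}
It is convenient to let $x$ range over $\mathbb R^d$; each coset of $\mathbb Z^d$ carries an independent copy of the lattice. On constants, $\Phi$ acts as the \emph{diagonal map} $y\mapsto\Psi(y\one)$, where $\one=(1,\dots,1)$.

Given a sequence of rules $\Psi_n$, with a common $B$ and with limit $\Psi_\infty$, we introduce
\begin{equation*}
L_n(y,\xi):=\sum_{\beta\in B}\partial_\beta\Psi_n(y\one)\,e^{i\beta\cdot\xi},
\qquad
A_n(\xi):=\frac12\sum_{\beta\in B}\partial_\beta\Psi_n(0)\,(\beta\cdot\xi)^2 .
\end{equation*}
The first is the symbol of the linearisation at a uniform state. The quadratic form $A_n$ is the \emph{inertial coefficient}.

\begin{defn}[Admissible sequence]\label{def:adm}
The rules $\Psi_n$ are admissible with parameters $(t,D,K)$ if the following hold.
\begin{enumerate}
\item[(A1)] $\Psi_n\to\Psi_\infty$ in $C^2$ on compact sets, and the diagonal maps $f_n$ form a Feigenbaum sequence with parameter $t$.
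\item[(A2)] The quadratic forms $K_n:=A_n/(2^nf_n''(0)\Lambda_n)$ converge to $K$.
\item[(A3)] The diffusion form
\begin{equation*}
D(\xi):=\int\frac{\sum_\beta\partial_\beta\Psi_\infty(y\one)(\beta\cdot\xi)^2}{2f_\infty'(y)}\,d\mu(y)
\end{equation*}
is positive definite, and for every real $\xi\notin2\pi\mathbb Z^d$,
\begin{equation*}
\chi(\xi):=\int\log\left|\frac{L_\infty(y,\xi)}{f_\infty'(y)}\right|d\mu(y)<0 .
\end{equation*}
\end{enumerate}
\end{defn}

We shall see that $|\Lambda_n|\asymp\lambda^n$. Thus (A2) gives $A_n=O((2\lambda)^n)$ and $A_\infty=0$, and the integrand defining $D$ extends continuously to $y=0$. Condition (A3) says that non-uniform perturbations of the uniform attractor decay, diffusively so at long wavelengths. For example, (\ref{eq:model}) with $0<\varepsilon<1$, $f=f_n$ and $b=b_n$ proportional to $2^n\Lambda_n$ is admissible, with $D(\xi)=\varepsilon|\xi|^2/2d$. So is any single rule with a Feigenbaum diagonal map that satisfies $A_\infty=0$ and (A3); its parameters are $(0,D,0)$.

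\subsection{The conjectured fixed point}

In this notation, the picture proposed in~\cite{KP,Kuz92,Kuz93} has three parts. There is an operator $\cG$ with $\cR\cG=\cG$ that acts on constants as $g$. Dissipatively coupled lattices at the accumulation of period doublings converge to $\cG$ under $\cR$, up to a linear change of the space variable. Finally, the only relevant symmetric perturbations are a change of parameter, expanded by $\delta$, and an inertial coupling, expanded by $\alpha/2$.

\section{Method for the doubled orbit}\label{sec:method}

Fix an admissible sequence. Throughout, $n$ is large, $f:=f_n$ and $h:=2^{-n/2}$. The constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line but do not depend on $n$. The relation $\asymp$ means that a ratio lies between two such positive constants.

\subsection{Coordinates along the critical orbit}

The field $\Lambda_n\,\cR^n\Phi_n(u)$ is obtained from $\Lambda_nu$ by $2^n$ steps of the rule $\Psi_n$, applied with the stencil $hB$. Put
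\begin{equation*}
c_j:=f^j(0),\qquad s_0:=\Lambda_n,\qquad s_j:=\tfrac12\Lambda_n^2\,(f^j)''(0)\quad(1\le j\le2^n),
\end{equation*}
so that $s_{j+1}=f'(c_j)s_j$ for $j\ge1$. Write the field after $j$ steps as $c_j+s_jw_j$. Then
\begin{equation}\label{eq:rec}
w_0=u,\qquad w_{j+1}=T_jw_j+N_j(w_j),\qquad \cR^n\Phi_n(u)=1+\tfrac12F_n''(0)\,w_{2^n}.
\end{equation}
Here $T_j$ is the convolution operator with symbol $m_j(h\xi)$, where $m_j:=(s_j/s_{j+1})L_n(c_j,\cdot)$, and
\begin{equation}\label{eq:N}
N_j(v)(x)=\frac{s_j^2}{s_{j+1}}\int_0^1(1-z)\,\Psi_n''(c_j\one+zs_j\mathbf v)[\mathbf v,\mathbf v]\,dz,
\qquad \mathbf v:=(v(x+h\beta))_{\beta\in B}.
\end{equation}
With $U_n(j,i):=T_{j-1}\cdots T_i$ and $U_n(j,j):=I$, the recursion becomes
\begin{equation}\label{eq:volterra}
w_j=U_n(j,0)u+\sum_{0\le i<j}U_n(j,i+1)N_i(w_i).
\end{equation}

To separate the two kinds of coupling, put $\ell_n(\xi):=L_n(0,\xi)$ and $M_n(y,\xi):=(L_n(y,\xi)-\ell_n(\xi))/f'(y)$. Then
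\begin{equation}\label{eq:symbols}
m_0=\frac{2\ell_n}{f''(0)\Lambda_n},\qquad m_j=M_n(c_j,\cdot)+\frac{\ell_n}{f'(c_j)}\quad(j\ge1).
\end{equation}
Both $M_n$ and $\ell_n$ are even trigonometric polynomials in $\xi$. By (A1), the coefficients of $M_n$ are continuous in $y\in[-1,1]$ and converge uniformly. For bounded $\zeta\in\mathbb C^d$ we have
\begin{equation}\label{eq:taylor}
M_n(y,\zeta)=1-D_{n,y}(\zeta)+O(|\zeta|^4),\qquad \ell_n(\zeta)=-A_n(\zeta)+O(|\zeta|^4),
\end{equation}
where the quadratic forms $D_{n,y}$ converge uniformly to forms $D_y$ with $\int D_y\,d\mu=D$.

\subsection{The limiting coefficients}

Let $r=i2^{-k}\in(0,1)$ be a dyadic rational, let $j=r2^n$, and let $G=g_{t/\delta^k}$. Since $f^j(y)=\Lambda_{n-k}F_{n-k}^i(y/\Lambda_{n-k})$, Definition~\ref{def:feig}(ii) gives
\begin{equation}\label{eq:coeff}
\frac{\Lambda_n}{c_j}\to b_r:=\frac{G^{2^k}(0)}{G^i(0)},
\qquad
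\frac{s_j}{2c_j}\to\gamma_r:=\frac{G^{2^k}(0)^2\,(G^i)''(0)}{4\,G^i(0)} .
\end{equation}
These numbers depend only on $r$ and $t$. Put $\gamma_0:=1$.

For $j=r2^n$ with $0\le r<1$ we have $c_j\to0$, $s_j\to0$ and $s_j^2/s_{j+1}\to2\gamma_r/f_\infty''(0)$. Also $\Psi_\infty''(0)[\one,\one]=f_\infty''(0)$. Hence (\ref{eq:N}) shows that, for a uniformly continuous field $v$,
\begin{equation}\label{eq:Nlimit}
\|v_n-v\|\to0\quad\Longrightarrow\quad\|N_j(v_n)-\gamma_rv^2\|\to0 .
\end{equation}
The convergence is uniform for $v$ in a bounded, uniformly equicontinuous set.

\subsection{Stability of approximate solutions}

All comparisons between solutions will use the following form of Gronwall's inequality.

\begin{lem}\label{lem:stab}
Let $i,j$ range over a finite ordered set, and let $W_j\ge1$ and $\omega_j\ge0$ satisfy $\sum\omega_jW_j^2\le H$. Suppose that
\begin{equation*}
w_j-z_j=e_j+\sum_{i<j}V_{ji}\bigl(N_i(w_i)-N_i(z_i)\bigr),
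\end{equation*}
where the $V_{ji}$ are linear, $\|V_{ji}\|\le HW_j$, $\|e_j\|\le\epsilon W_j$, and
\begin{equation*}
\|N_i(v)-N_i(z_i)\|\le H\omega_iW_i\|v-z_i\|\qquad\mbox{whenever }\|v-z_i\|\le W_i .
\end{equation*}
If $\epsilon e^{H^3}\le1$, then $\|w_j-z_j\|\le\epsilon e^{H^3}W_j$ for all $j$.
\end{lem}

\begin{proof}
Put $d_j:=\|w_j-z_j\|/W_j$. If $d_i\le1$ for all $i<j$, then $d_j\le\epsilon+H^2\sum_{i<j}\omega_iW_i^2d_i$. By induction, $d_j\le\epsilon\prod_{i<j}(1+H^2\omega_iW_i^2)\le\epsilon e^{H^3}\le1$.
\end{proof}

\section{Bounds along the critical orbit}\label{sec:orbit}

For $0<j<2^n$ let $\nu(j)$ be the exponent of the largest power of $2$ dividing $j$, and let $\nu(0):=n$. We call $\nu(j)$ the \emph{depth} of the time $j$. The strength of the nonlinearity at time $j$ is measured by
\begin{equation*}
\omega_0:=1,\qquad\omega_j:=|s_j/c_j|\quad(0<j<2^n).
\end{equation*}

\subsection{Geometry of the orbit}

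For $m\le n$ let $I_j^m:=f^j([-|\Lambda_m|,|\Lambda_m|])$.

\begin{lem}\label{lem:geom}
Let $0\le l\le m\le n$.
\begin{enumerate}
\item[(a)] $|\Lambda_m|\asymp\lambda^m$, and $|y|\asymp\lambda^{\nu(j)}$ for $y\in I_j^m$ and $0<j<2^m$.
\item[(b)] $|I_j^m|\le C\theta^m$ and $|I^n_j|\asymp|s_j|$, for $1\le j\le 2^m$ and $1\le j\le2^n$ respectively.
\item[(c)] If $0\le p<2^n$ and $\nu(p)\ge m$, then
\begin{equation}\label{eq:local}
\sum_{p<j<p+2^m,\ \nu(j)\le l}\omega_j\le C\,\theta^{m-l}\lambda^{2(\nu(p)-m)}\,\omega_p .
\end{equation}
In particular, $\sum_{\nu(j)\le n-k}\omega_j\le C\theta^k$.
\end{enumerate}
\end{lem}

\begin{proof}
By Definition~\ref{def:feig}, the maps $F_m$ lie in a compact set of unimodal maps, and those with $m<n$ lie in a compact set of renormalisable maps. Moreover $\sum_m\|F_m-g\|\le C$. As $|\Lambda_m|=\prod_{i<m}\lambda_{F_i}$, we get $|\Lambda_m|\asymp\lambda^m$. If $\nu(j)=l<m$, then $I_j^m\subset\Lambda_l\cdot[F_l(\lambda_{F_l}),1]$. This proves (a).

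For a $k$ times renormalisable map $F$, let $\Sigma_k(F)$ be the total length of the first $2^k$ images of its central interval of level $k$. The even-numbered images have total length $\lambda_F\Sigma_{k-1}(RF)$. Each odd-numbered image lies in $[F(\lambda_F),1]$ and is mapped onto the next even-numbered one. Therefore
\begin{equation*}
\Sigma_k(F)\le\lambda_F\Bigl(1+\max_{[F(\lambda_F),1]}|F'|^{-1}\Bigr)\Sigma_{k-1}(RF).
\end{equation*}
At $F=g$ the factor is less than $2\lambda<1$, and all but boundedly many of the $F_i$ are close to $g$. Hence $\Sigma_{m-l}(F_l)\le C\theta^{m-l}$. This gives the first part of (b), and also
\begin{equation}\label{eq:lengths}
\sum_{0<j<2^m,\ \nu(j)\le l}\lambda^{-\nu(j)}|I_j^m|\le C\theta^{m-l}.
\end{equation}
Since $|f''(y)/f'(y)|\le C/|y|$, it follows from (a) and (\ref{eq:lengths}) that $f^{j-1}$ has bounded distortion on $I_1^m$ for $1\le j\le2^m$. As $|I_1^m|\asymp\lambda^{2m}$, we obtain $|(f^{j-1})'|\asymp\lambda^{-2m}|I_j^m|$ on $I_1^m$. Taking $m=n$ completes (b).

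For (c), note that $c_{p+1}\in I_1^m$ and $|s_{p+1}|\asymp\lambda^{2\nu(p)}\omega_p$. For $0<i<2^m$ we have $\nu(p+i)=\nu(i)$, and so
\begin{equation*}
\omega_{p+i}\asymp\lambda^{2(\nu(p)-m)}\omega_p\cdot\lambda^{-\nu(i)}|I_i^m| .
\end{equation*}
Now apply (\ref{eq:lengths}). The last assertion follows from the case $p=0$, $m=n$.
\end{proof}

A \emph{window} is a set of $\tau$ consecutive times in $[0,2^n)$. The point $c_j$ lies in $I^m_{j\bmod2^m}$. These intervals are short, by (b), and for fixed $m$ they converge to the corresponding intervals of $f_\infty$. Hence, for continuous $\varphi$,
\begin{equation}\label{eq:equi}
\sum_{j\in\mathrm{window}}\varphi(c_j)=\tau\int\varphi\,d\mu+o(\tau)\qquad(\tau\to\infty),
\end{equation}
uniformly in the window, in $n$ (note that $2^n\ge\tau$), and in $\varphi$ from a compact set.

\subsection{Choice of weights}

We set $W_0:=1$ and, for $1\le j\le2^n$,
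\begin{equation}\label{eq:W}
W_j:=1+\max_{0\le p<j\le p+2^{\nu(p)}}\lambda^{-\nu(p)}\left(\frac{(2\lambda)^n}{j-p}+\frac1{(j-p)^2}\right).
\end{equation}
These weights will bound the linear propagators. They can be as large as $\lambda^{-n}$, just after a close approach to the critical point.

Given $k$ with $2k<n$, we call a time \emph{major} if it is a multiple of $2^{n-k}$, and \emph{minor} otherwise. A minor time is \emph{early} if it is less than $2^k$ steps after the preceding major time, and \emph{late} otherwise.

\begin{lem}\label{lem:weights}
We have $W_{2^n}\le3$, and $W_{r2^n}$ is bounded in $n$ for each dyadic $r$. Moreover,
\begin{equation*}
\sum_{0\le j<2^n}\omega_jW_j^2\le C,\qquad\sum_{j\ \mathrm{late}}\omega_jW_j^2\le C\theta^k .
\end{equation*}
\end{lem}

\begin{proof}
Put $\eta_m:=(2\lambda)^{n-m}+(4\lambda)^{-m}$. By (\ref{eq:lambda}), $\eta_m\le2$ and $\sum_{m\le n}\eta_m^2\le C$. If $2^m\le j-p<2^{m+1}$, then the term indexed by $p$ in (\ref{eq:W}) is at most $\lambda^{m-\nu(p)}\eta_m$. If $2^{\nu(p)}$ divides $j$, then $m=\nu(p)$ and this term is at most $2$. Thus $W_{2^n}\le3$. For $j=i2^{n-k}$, every other $p$ has $\nu(p)>n-k$ and $m\ge n-k$, so $W_j\le3+2\lambda^{-k}$.

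In general, $W_j^2\le C+2\sum\lambda^{2(m-\nu(p))}\eta_m^2$, the sum being over the pairs $(p,m)$ with $m<\nu(p)$ and $2^m\le j-p<2^{m+1}$. Multiply by $\omega_j$ and sum over $j$. By (\ref{eq:local}), with $m+1$ in place of $m$, the pair $(p,m)$ contributes at most $C\omega_p\eta_m^2$. Since $\sum\omega_p\le C$, the first sum is bounded.

Now sum over late $j$ only. The constant term, and the pairs with $p$ minor, contribute at most $C\theta^k$, by Lemma~\ref{lem:geom}(c). If $p$ is major, then $m\ge k$. Since $\nu(j)<n-k$, (\ref{eq:local}) bounds the contribution of $(p,m)$ by $C\omega_p\eta_m^2\min(1,\theta^{m-n+k})$. Finally,
\begin{equation*}
\sum_{k\le m\le n}\eta_m^2\min(1,\theta^{m-n+k})\le2\sum_{m\ge k}(4\lambda)^{-2m}+2\sum_{i\ge0}(2\lambda)^{2i}\min(1,\theta^{k-i}),
\end{equation*}
which is exponentially small in $k$.
\end{proof}

In particular $|s_j|W_j\le C$ for $j<2^n$. Also $|s_j^2/s_{j+1}|\asymp\omega_j$. Thus Taylor's formula gives, for each $H$, a constant $C_H$ such that
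\begin{equation}\label{eq:Nlip}
\|N_j(v)-N_j(v')\|\le C_H\,\omega_j\bigl(\|v\|+\|v'\|\bigr)\|v-v'\|\qquad\mbox{if }\|v\|,\|v'\|\le HW_j .
\end{equation}

\section{Bounds for the linear propagators}\label{sec:linear}

\subsection{Stability in the maximum norm}

\begin{lem}\label{lem:linear}
Let $0\le i<j\le2^n$ and $\tau=j-i$. The Fourier coefficients $P(\beta)$, $\beta\in\mathbb Z^d$, of $m_i\cdots m_{j-1}$ satisfy
\begin{equation*}
\sum_\beta|P(\beta)|\,e^{|\beta|/(2\sqrt\tau)}\le CW_j .
\end{equation*}
In particular, $\|U_n(j,i)\|\le CW_j$.
\end{lem}

\begin{proof}
The window $[i,j)$ contains a unique time $p$ of greatest depth, and $j\le p+2^{\nu(p)}$. Every other time $l$ in the window has $2^{\nu(l)}<\tau$, and at most $2\tau2^{-\nu}$ of these times have depth $\nu$. Writing $\sum'$ for a sum over them, we deduce from (\ref{eq:lambda}) that
\begin{equation}\label{eq:sums}
{\sum}'\lambda^{-2\nu(l)/3}\le C\tau,\qquad{\sum}'\bigl((2\lambda)^n\lambda^{-\nu(l)}\bigr)^{4/5}\le C\tau^{4/5}.
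\end{equation}
Indeed, the first sum is dominated by the smallest depths. The second is dominated by the largest possible depth $m=\lfloor\log_2\tau\rfloor$, and $(2\lambda)^n\lambda^{-m}\le2^m$.

Let $\zeta=\xi+i\xi'$, where $\xi\in[-\pi,\pi]^d$ and $|\xi'|\le\tau^{-1/2}$. We claim that
\begin{equation}\label{eq:gauss}
\prod_{l\ne p}|m_l(\zeta)|\le Ce^{-c\tau|\xi|^2}.
\end{equation}
For bounded $\tau$ this is clear, because the depths $\nu(l)$ are then bounded. So we may assume that $\tau$, and hence $n$, is large.

\emph{Long waves.} Suppose that $|\xi|\le\rho$, where $\rho$ is small. By (\ref{eq:symbols}), (\ref{eq:taylor}) and (A2),
\begin{equation*}
|m_l(\zeta)|\le|M_n(c_l,\zeta)|\,\bigl(1+C(2\lambda)^n\lambda^{-\nu(l)}|\zeta|^2\bigr)\bigl(1+C\lambda^{-\nu(l)}|\zeta|^4\bigr).
\end{equation*}
Take logarithms and sum. For the first factor use (\ref{eq:taylor}) and (\ref{eq:equi}). For the other two use $\log(1+z)\le z^q/q$, with $q=4/5$ and $q=2/3$ respectively, and then (\ref{eq:sums}). We obtain
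\begin{equation*}
{\sum}'\log|m_l(\zeta)|\le-\tau D(\xi)+\tau D(\xi')+o(\tau)|\zeta|^2+C(\tau|\zeta|^2)^{4/5}+C\tau|\zeta|^{8/3}.
\end{equation*}
For $\rho$ small and $\tau$ large, the right-hand side is at most $C-c\tau|\xi|^2$.

\emph{Short waves.} Suppose that $|\xi|\ge\rho$, and fix $\epsilon>0$. For $\tau$ large,
\begin{equation*}
\log|m_l(\zeta)|\le\log\frac{|L_\infty(c_l,\xi)|+\epsilon}{|f'(c_l)|+\epsilon}+\log\Bigl(1+\frac{\epsilon}{|f'(c_l)|}\Bigr).
\end{equation*}
By (\ref{eq:sums}), the last terms sum to at most $C\tau\epsilon^{2/3}$. By (\ref{eq:equi}), the first terms sum to at most $\tau\chi_\epsilon(\xi)+o(\tau)$, where
\begin{equation*}
\chi_\epsilon(\xi):=\int\log(|L_\infty(y,\xi)|+\epsilon)\,d\mu-\int\log|f_\infty'|\,d\mu .
\end{equation*}
The second integral is finite, by Lemma~\ref{lem:geom}(a). The functions $\chi_\epsilon$ are continuous and decrease to $\chi$ as $\epsilon\to0$. By (A3) and compactness, $\chi_\epsilon\le-c$ on the range considered for all small $\epsilon$. This completes the proof of (\ref{eq:gauss}).

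The remaining factor satisfies
\begin{equation*}
|m_p(\zeta)|\le C+C\lambda^{-\nu(p)}\bigl((2\lambda)^n|\zeta|^2+|\zeta|^4\bigr),
\end{equation*}
also when $p=0$. In the Fourier integral for $P(\beta)$, shift the contour to $\xi'=-\tau^{-1/2}\beta/|\beta|$. This gives
\begin{equation*}
|P(\beta)|\le C\tau^{-d/2}e^{-|\beta|/\sqrt\tau}\Bigl(1+\lambda^{-\nu(p)}\bigl((2\lambda)^n\tau^{-1}+\tau^{-2}\bigr)\Bigr).
\end{equation*}
Since $\tau\ge j-p$, the last bracket is at most $W_j$. Summing over $\beta$ proves the lemma.
\end{proof}

\subsection{The scaling limit}

By Lemma~\ref{lem:geom}(a), $|b_r|\asymp\lambda^k$ when $r$ has exact denominator $2^k$. As $2\lambda<1$, we have $\sum_r|b_r|<\infty$. For dyadic $0\le s<r\le1$, let $U_K(r,s)$ be the convolution operator with symbol
\begin{equation}\label{eq:UK}
e^{-(r-s)D(\xi)}\prod_{s<q<r}\bigl(1-b_qK(\xi)\bigr),
\end{equation}
the product being over dyadic $q$. We write $K(\nabla)$ for the differential operator with symbol $-K(\xi)$, and put $W(r):=\liminf_nW_{r2^n}$.

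\begin{lem}\label{lem:limit}
The operators $U_K(r,s)$ and $U_K(r,0)K(\nabla)$ are convolutions with measures of total variation at most $CW(r)$. As $n\to\infty$,
\begin{equation*}
U_n(r2^n,s2^n+1)v\to U_K(r,s)v,\qquad U_n(r2^n,0)v\to2U_K(r,0)K(\nabla)v
\end{equation*}
in the supremum norm, uniformly for $v$ in a bounded, uniformly equicontinuous set.
\end{lem}

\begin{proof}
Fix $\xi\in\mathbb R^d$. For $l\ge1$, (\ref{eq:symbols}) and (\ref{eq:taylor}) give
\begin{equation*}
m_l(h\xi)=1-h^2D_{n,c_l}(\xi)-\frac{f''(0)\Lambda_n}{f'(c_l)}K_n(\xi)+O\bigl(h^4\lambda^{-\nu(l)}\bigr).
\end{equation*}
The error terms sum to $O((4\lambda)^{-n})$. The inertial terms at minor times have absolute sum $O((2\lambda)^k)$. At a major time $l=q2^n$, the factor tends to $1-b_qK(\xi)$, by (\ref{eq:coeff}). By (\ref{eq:equi}), the diffusion terms with $s2^n<l<r2^n$ sum to $(r-s)D(\xi)+o(1)$. Letting $n\to\infty$ and then $k\to\infty$, we see that the product of these factors tends to (\ref{eq:UK}). Similarly, $m_0(h\xi)\to-2K(\xi)$.

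By Lemmas~\ref{lem:weights} and~\ref{lem:linear}, the kernels are signed measures on $h\mathbb Z^d$ with bounded total variation and uniformly exponential tails. Their Fourier transforms converge, so the measures converge weakly, and total variation is lower semicontinuous. The translates of the fields $v$ are relatively compact for locally uniform convergence, which gives the stated uniformity.
\end{proof}

\section{The universal operator}\label{sec:universal}

Fix a positive definite form $D$, which we omit from the notation. The limit of (\ref{eq:rec}) is formally the impulsive reaction--diffusion equation
\begin{equation}\label{eq:pde}
\partial_rw=D(\nabla)w+\sum_{q}\bigl(\gamma_qw^2+b_qK(\nabla)w\bigr)\,\delta_q(r),\qquad w(0+)=u^2+2K(\nabla)u,
\end{equation}
where $q$ runs over the dyadic rationals in $(0,1)$ and $\delta_q$ is a unit impulse at time $q$. To give it a meaning, let $\DD_k:=\{i2^{-k}:1\le i\le2^k\}$, and define $w^k(r)$ for $r\in\DD_k$ recursively by
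\begin{equation}\label{eq:chain}
w^k(r)=U_K(r,0)\bigl(u^2+2K(\nabla)u\bigr)+\sum_{s\in\DD_k,\ s<r}\gamma_s\,U_K(r,s)\,w^k(s)^2 .
\end{equation}

\subsection{Bounds for the limiting propagators}

A linear change of the space variable reduces the construction to the case $D(\xi)=|\xi|^2/4d$. This form comes from (\ref{eq:model}) with $\varepsilon=1/2$, $b=0$ and $f_n$ in the quadratic family. Add to that rule the linear term with symbol
\begin{equation}\label{eq:modelK}
\ell_n(\xi)=-2^nf_n''(0)\Lambda_n\,K(\sin\xi_1,\dots,\sin\xi_d).
\end{equation}
The result is an admissible sequence with parameters $(t,D,K)$, for any $t\in J$ and any $K$.

The proofs in Section~\ref{sec:linear} do not use the fact that $K$ is real. They therefore apply to the symbols (\ref{eq:modelK}) with complex $K$, uniformly for $\|K\|\le1$ and $t\in J$. Paired with a Schwartz function, the kernels are holomorphic in $K$. So Lemma~\ref{lem:limit} and the Schwarz lemma give
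\begin{equation}\label{eq:Kdep}
\|U_K(r,s)-U_0(r,s)\|+\|U_K(r,0)K(\nabla)\|\le C\|K\|\,W(r)\qquad(\|K\|\le1).
\end{equation}
Also, by (\ref{eq:coeff}), Lemma~\ref{lem:weights} and Fatou's lemma,
\begin{equation}\label{eq:gammasum}
\sum_{0<r<1}|\gamma_r|\,W(r)^2\le C,\qquad W(1)\le3 .
\end{equation}

\subsection{Convergence of the truncations}

\begin{prop}\label{prop:G}
There are $\sigma,\kappa>0$ such that, for $t\in J$, $\|K\|\le\kappa$ and $\|u\|\le1+\sigma$, we have $\|w^k(r)\|\le CW(r)$ for all large $k$, and the limit
\begin{equation}\label{eq:G}
\cG_{t,K}(u):=1+\tfrac12g_t''(0)\lim_{k\to\infty}w^k(1)
\end{equation}
exists in the supremum norm, uniformly in $u$. If $\|u\|\le1$, then $\|\cG_{t,K}(u)\|\le1+\sigma$. If $u$ is uniformly continuous, then so are $w^k(r)$ and $\cG_{t,K}(u)$.
\end{prop}

\begin{proof}
\emph{Constant data.} Consider the scalar orbit $y_j:=(f^j(\Lambda_n)-c_j)/s_j$, which is (\ref{eq:rec}) with $u\equiv1$. It is bounded, by Lemma~\ref{lem:geom}(b). By Definition~\ref{def:feig}(ii), $y_{r2^n}$ converges to a number $y(r)$. We have $y_1\to1$ and $y_{j+1}=y_j+N_j(y_j)$ for $j\ge1$. Hence (\ref{eq:Nlimit}), (\ref{eq:Nlip}) and Lemma~\ref{lem:geom}(c) give
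\begin{equation*}
y(r)=1+\sum_{s\in\DD_k,\ s<r}\gamma_s\,y(s)^2+O(\theta^k)\qquad(r\in\DD_k).
\end{equation*}
Let $y^k$ be the solution of (\ref{eq:chain}) for $u\equiv1$. Lemma~\ref{lem:stab}, with all weights equal to $1$, gives $y^k(r)=y(r)+O(\theta^k)$. For $r<1$, Lemma~\ref{lem:geom}(a) gives
\begin{equation*}
1+2\gamma_ry(r)=\lim_nf^j(\Lambda_n)/c_j\ge c>0\qquad(j=r2^n).
\end{equation*}
So, for large $k$, the map $z\mapsto z+\gamma_rz^2$ is increasing between $0$ and $y^k(r)$.

\emph{The case $K=0$, $\|u\|\le1$.} Now (\ref{eq:chain}) starts from $u^2$ and alternates the heat flow, for time $2^{-k}$, with the pointwise maps $z\mapsto z+\gamma_rz^2$. The maximum principle gives $0\le w^k(r)\le y^k(r)\le C$.

\emph{The general case.} Let $\bar u:=\max(-1,\min(1,u))$, and let $z(r)$ be the solution of (\ref{eq:chain}) with data $\bar u$ and $K=0$. By (\ref{eq:Kdep}) and (\ref{eq:gammasum}), $z$ satisfies the equation for $(K,u)$ up to an error of at most $C(\|K\|+\|u-\bar u\|)W(r)$. For small $\kappa$ and $\sigma$, Lemma~\ref{lem:stab} applies, with $\omega_r=|\gamma_r|$, and gives
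\begin{equation}\label{eq:near}
\|w^k(r)-z(r)\|\le C\bigl(\|K\|+\|u-\bar u\|\bigr)W(r).
\end{equation}
In particular $\|w^k(r)\|\le CW(r)$.

If $k'>k$, then the restriction of $w^{k'}$ to $\DD_k$ satisfies the equation for $w^k$ up to an error of at most $CW(r)\sum_{s\notin\DD_k}|\gamma_s|W(s)^2$. By (\ref{eq:gammasum}) the sum tends to $0$, so Lemma~\ref{lem:stab} shows that $w^k(1)$ is a Cauchy sequence.

We have $1+\frac12g_t''(0)y(1)=g_t(1)$. Thus, for $\|u\|\le1$, the field $\cG_{t,0}(u)$ takes values in $[g_t(1),1]$. By (\ref{eq:near}), $\|\cG_{t,K}(u)\|\le1+C\kappa$, and we decrease $\kappa$ so that $C\kappa\le\sigma$. Finally, uniform continuity is preserved by products, convolutions and uniform limits.
\end{proof}

Since $\lambda_{g_t}<1$ on the compact set of $t\in J$ with $\delta t\in J$, we may also assume that $\lambda_{g_t}(1+\sigma)\le1$ for these $t$.

\section{Results}\label{sec:results}

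\subsection{Existence and universality of the fixed point}

\begin{thm}[The renormalisation fixed point for coupled map lattices]\label{thm:main}
Let $d\ge1$, let $D$ be positive definite, and let $\sigma$, $\kappa$ and $\cG_{t,K}$ be as in Proposition~\ref{prop:G}. Let $t\in J$ and $\|K\|\le\kappa$, and let $u$ be a uniformly continuous field with $\|u\|\le1+\sigma$.
\begin{enumerate}
\item[(i)] For every admissible sequence of rules with parameters $(t,D,K)$, and all fields $u_n$ with $\|u_n-u\|\to0$,
\begin{equation*}
\|\cR^n\Phi_n(u_n)-\cG_{t,K}(u)\|\to0 .
\end{equation*}
\item[(ii)] If $\delta t\in J$ and $K':=K/(2g_t(1))$ satisfies $\|K'\|\le\kappa$, then
\begin{equation*}
\cR\cG_{t,K}(u)=\cG_{\delta t,K'}(u).
\end{equation*}
\end{enumerate}
In particular, $\cG:=\cG_{0,0}$ is a fixed point of $\cR$. Up to a linear change of the space variable, it depends only on $d$. The transformation $\cR$ multiplies $t$ by $\delta$ and, at $t=0$, multiplies $K$ by $\alpha/2=-1.251\ldots$.
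\end{thm}

\begin{proof}
(i) Let $w_j$ solve (\ref{eq:rec}) with $w_0=u_n$. Fix a large $k$, and put $w^k(0):=u$. We construct an approximate solution $z_j$ by keeping the exact linear part and prescribing the nonlinear terms:
\begin{equation*}
z_0:=u_n,\qquad z_{j+1}:=T_jz_j+Q_j,\qquad
Q_j:=\begin{cases}\gamma_rw^k(r)^2&\mbox{if $j=r2^n$ is major,}\\0&\mbox{if $j$ is minor.}\end{cases}
\end{equation*}
By Proposition~\ref{prop:G} and (\ref{eq:gammasum}), $\sum_j\|Q_j\|\le C$. Hence Lemma~\ref{lem:linear} gives
\begin{equation}\label{eq:zbound}
\|z_j\|\le CW_j,
\end{equation}
with $C$ independent of $k$. By Lemma~\ref{lem:limit}, the boundedness of $W_{r2^n}$, and (\ref{eq:chain}),
\begin{equation}\label{eq:zlimit}
\|z_{r2^n}-w^k(r)\|\to0\qquad(r\in\DD_k\cup\{0\}).
\end{equation}
Subtracting the equation for $z$ from (\ref{eq:volterra}), we obtain the identity in Lemma~\ref{lem:stab}, with $V_{ji}=U_n(j,i+1)$ and
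\begin{equation*}
\|e_j\|\le CW_j\sum_{0\le i<2^n}\|N_i(z_i)-Q_i\| .
\end{equation*}
We estimate this sum separately over the three kinds of time.

\emph{Major times.} There are $2^k$ of these, and each term tends to $0$, by (\ref{eq:zlimit}) and (\ref{eq:Nlimit}).

\emph{Late times.} By (\ref{eq:Nlip}) and (\ref{eq:zbound}), each term is at most $C\omega_iW_i^2$. By Lemma~\ref{lem:weights}, their sum is at most $C\theta^k$.

\emph{Early times.} There are fewer than $4^k$ of these. Let $i$ be one, and let $p$ be the preceding major time. By (\ref{eq:local}) with $m=k$, we have $\omega_i\le C_k\lambda^{2n}$, where $C_k$ depends on $k$. The coefficients of $\ell_n$ are bounded and sum to zero, and $z_p$ converges uniformly to a uniformly continuous field. So the operator with symbol $\ell_n(h\xi)$, applied to $z_p$, gives a field of norm $o(1)$. By (\ref{eq:symbols}), it follows that $\lambda^n\|z_{p+1}\|\to0$. The times between $p$ and $i$ have depth less than $k$, so the corresponding operators $T_l$ have norm at most $C_k$. Hence $\lambda^n\|z_i\|\to0$. By (\ref{eq:Nlip}), $\|N_i(z_i)\|\le C\omega_i\|z_i\|^2\to0$.

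Thus $\|e_j\|\le(C\theta^k+o(1))W_j$. The other hypotheses of Lemma~\ref{lem:stab} follow from Lemmas~\ref{lem:weights} and~\ref{lem:linear}, (\ref{eq:Nlip}) and (\ref{eq:zbound}), with a constant $H$ that is independent of $n$ and $k$. For large $k$ we conclude, using (\ref{eq:zlimit}), that
\begin{equation*}
\limsup_{n\to\infty}\|w_{2^n}-w^k(1)\|\le C\theta^k .
\end{equation*}
Now let $k\to\infty$, and use (\ref{eq:rec}), (\ref{eq:G}) and $F_n''(0)\to g_t''(0)$.

(ii) Linear changes of the space variable commute with $\cR$. We may therefore assume that $D(\xi)=|\xi|^2/4d$, and take the admissible sequence given by (\ref{eq:modelK}). Applying (i) to constant fields shows that $\cG_{t,K}$ acts on $[-1,1]$ as $g_t$.

Since $\Lambda_{n+1}=F_n(1)\Lambda_n$, the same sequence of rules, with $\Psi_n$ given the index $n+1$, is admissible with parameters $(\delta t,D,K')$. By (i), $\cR^{n+1}\Phi_n(u)\to\cG_{\delta t,K'}(u)$. On the other hand,
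\begin{equation*}
\cR^{n+1}\Phi_n(u)=S_n^{-1}\circ\cR^n\Phi_n\circ\cR^n\Phi_n\circ S_n(u),
\end{equation*}
where $S_n$ and $S$ denote the rescalings associated with $F_n$ and $g_t$. We have $S_nu\to Su$ and $\|Su\|\le1$. By Proposition~\ref{prop:G}, $\cG_{t,K}(Su)$ is uniformly continuous and has norm at most $1+\sigma$. Two applications of (i) show that the right-hand side tends to $\cR\cG_{t,K}(u)$.
\end{proof}

\subsubsection*{Nondegeneracy}

The two expanding directions are genuine, in the sense that different pairs $(t,K)$ give different operators. The action on constants determines $g_t$. For small $u$, Lemma~\ref{lem:stab} with $z=0$ gives $\|w^k(r)\|\le C\|u\|W(r)$, so that by (\ref{eq:chain}) and (\ref{eq:gammasum}),
\begin{equation*}
\cG_{t,K}(u)=1+g_t''(0)\,U_K(1,0)K(\nabla)u+O(\|u\|^2).
\end{equation*}
The symbol of the linear term is $-g_t''(0)K(\xi)+O(|\xi|^4)$, which determines $K$.

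\subsection{Arbitrary initial fields}

For the usual diffusive coupling, no regularity of the initial field is needed. We identify a configuration on the rescaled lattice $h\mathbb Z^d$ with the field that is constant on each cell $h(\beta+[0,1)^d)$.

\begin{cor}\label{cor:kaneko}
Let $0<\varepsilon<1$, let $f_n$ be a Feigenbaum sequence with parameter $t$, and let $\Phi_n(u)=(1+\varepsilon\triangle)f_n(u)$. With $D(\xi)=\varepsilon|\xi|^2/2d$,
\begin{equation*}
\sup_{u:\,h\mathbb Z^d\to[-1,1]}\|\cR^n\Phi_n(u)-\cG_{t,0}(u)\|\to0 .
\end{equation*}
\end{cor}

\begin{proof}
Extend the $f_n$ to $\mathbb R$ so that they converge in $C^2$, and let $P$ be the averaging operator $1+\varepsilon\triangle$ on $h\mathbb Z^d$. Here $T_0=0$, $T_j=P$ for $j\ge1$, and $N_0(u)=P(u^2)+o(1)$ uniformly in $u$. Repeat the proof of Theorem~\ref{thm:main}(i) with $Q_0:=P(u^2)$.

The local limit theorem for the aperiodic random walk $P$ gives $\|P^{r2^n}v-U_0(r,0)v\|\to0$, uniformly over configurations $v$ with $\|v\|\le1$. For $r\in\DD_k$, the fields $w^k(r)$ are Lipschitz uniformly in $u$, because each results from applying the heat flow for time $2^{-k}$ to a bounded field. Thus (\ref{eq:zlimit}) for $r>0$, and the estimate at major times, hold uniformly in $u$. The estimate at late times is unchanged. At early times $\|z_i\|\le C$, because $\|P\|=1$, while $\omega_i\to0$.
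\end{proof}

\section{Conclusions and future work}\label{sec:conclusions}

We have constructed the fixed point of the doubling transformation for extended systems conjectured in~\cite{KP}, and determined its universality class among finite-range symmetric rules that satisfy the stability condition (A3). Such a rule enters the scaling limit only through the parameter $t$, the diffusion form $D$, which fixes the units of length, and the inertial form $K$. For rules with the symmetry of the cubic lattice, both forms are multiples of $|\xi|^2$, and one recovers the three parameters of Kuznetsov's theory. Inertial terms of fourth order in the wave number are irrelevant, because $4\lambda>1$.

Our theorem concerns the convergence of orbits of $\cR$. It gives no rate, and it does not describe the spectrum of the derivative of $\cR$ in a Banach space of operators; both would be natural refinements. We have also restricted attention to small $K$ and to $D>0$. Purely inertial coupling should call for the different spatial scaling $|\alpha|^{1/2}$, and rules without reflection symmetry for additional drift parameters.

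The explicit form (\ref{eq:pde}) opens the dynamics of $\cG_{t,K}$ itself to study, analytically or by validated numerics. Its domain walls, and its spatially chaotic states beyond the accumulation of period doublings, would be of particular interest.

\end{document}
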